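\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}

\begin{document}

\title{Asymptotic stability of Benjamin-Ono solitons\\ under non-decaying perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove asymptotic stability of the Benjamin-Ono solitons for perturbations of infinite mass, small only in the uniformly local $L^2$ norm. The solution converges to a soliton in time average if and only if the perturbation has zero mean square on the right half-line. No decay is required on the left. The convergence holds for all times if the perturbation is $o(x^{-1/2})$ at $+\infty$, and this rate is sharp. For large data which are square integrable only on the right, we obtain a quantitative resolution into solitons ahead of the background.
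\end{abstract}

\section{Introduction}

We study real solutions of the Benjamin-Ono equation
\begin{equation}\label{BO}
u_t+\mathcal Hu_{xx}+uu_x=0,\qquad (t,x)\in\R\times\R,
\end{equation}
where the Hilbert transform is normalized by $\mathcal H\partial_x=-|D|$, $D=-i\partial_x$. The flow is global and continuous on $L^2$ (Ionescu and Kenig \cite{IK}), and on $H^s$ for $s>-\frac12$ (Killip, Laurens and Vi\c san \cite{KLV}). The solitons are the solutions $Q_c(x-x_0-ct)$, with
$$Q_c(x)=\frac{4c}{1+c^2x^2},\quad c>0,\qquad Q=Q_1.$$
Our starting point is the following theorem of Kenig and Martel.

\medskip
\noindent\textbf{Asymptotic stability in the energy space (\cite{KM}).}
\emph{If $\alpha=\|u_0-Q\|_{H^{1/2}}$ is small, there are $c^+=1+O(\alpha)$ and a $C^1$ function $\rho$ with $\rho'(t)\to c^+$ such that, as $t\to+\infty$, $u(t,\cdot+\rho(t))\rightharpoonup Q_{c^+}$ in $H^{1/2}$ and $\|u(t)-Q_{c^+}(\cdot-\rho(t))\|_{L^2(x>t/10)}\to0$.}
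\medskip

Much more is now known, mainly thanks to G\'erard's explicit formula \cite{G}. Gassot, G\'erard and Miller \cite{GGM} proved soliton resolution for regular decaying data. Badreddine, Killip and Vi\c san \cite{BKV} proved asymptotic stability of multisolitons in $L^2$. Pan and Tian \cite{PT} obtained resolution results in $H^s$, $s>-\frac12$. Frank and Read \cite{FR} proved a modified soliton resolution for all data in $H^s$, $s\ge0$. All these works assume that a Sobolev norm of $u_0$ on the whole line is finite. For non-decaying data, the Cauchy problem has been studied: see \cite{ILS} for bore-like data and Wang \cite{Wa} for smooth bounded data.

Solitons move to the right and radiation moves to the left. One may thus hope that only the behavior of $u_0$ at $+\infty$ matters, although the equation is nonlocal. We prove this and we find the exact condition. Set
$$\|v\|_{\ul}=\sup_{y}\|v\|_{L^2(y,y+1)},\qquad \|v\|_*^2=\int\frac{v^2}{1+x^2}\,dx,\qquad \mathcal X=L^2(\R)+H^1_{\ul}(\R),$$
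where $H^1_\ul$ is defined by $\|v\|_\ul+\|v'\|_\ul<\infty$. The space $\mathcal X$ contains $L^2$ and all bounded Lipschitz functions. For real $u_0\in\mathcal X$, \emph{the solution} $u(t)$ is the limit for $\|\cdot\|_*$ of the solutions with regularized and truncated data. It exists for all times, it solves \eqref{BO} in the sense of distributions, and it is the usual solution if $u_0\in L^2$ (Proposition \ref{FLOW}).

\begin{theorem}[Asymptotic stability under non-decaying perturbations]\label{TH1}\quad\\
There exist $C,\alpha_0>0$ such that, for $u_0\in\mathcal X$ with $\|u_0-Q\|_\ul=\alpha\le\alpha_0$, the following properties are equivalent.
\begin{description}
\item{\rm (a)} $\displaystyle\lim_{R\to+\infty}\frac1R\int_0^Ru_0^2\,dx=0$.
\item{\rm (b)} There are $c^+$ with $|c^+-1|\le C\alpha$ and a $C^1$ function $\rho$ with $\rho'(t)\to c^+$ such that $\eta(t)=u(t,\cdot+\rho(t))-Q_{c^+}$ satisfies
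$\displaystyle\lim_{T\to+\infty}\frac1T\int_0^T\|\eta(t)\|_*^2\,dt=0.$
\end{description}
When they hold, one can choose $\rho(t)=c^+t+O(\log t)$ in such a way that, as $t\to+\infty$:
\begin{description}
\item{\rm (i)} if $u_0=u_1+u_2\in L^2+H^1_\ul$ with $\|u_2\|_{H^1(R,2R)}\to0$ as $R\to+\infty$, then $\|\eta(t)\|_*\to0$;
\item{\rm (ii)} if $u_0\in L^2(0,+\infty)$, then $\|\eta(t)\|_*\to0$ and $\|u(t)-Q_{c^+}(\cdot-\rho(t))\|_{L^2(x>t/10)}\to0$.
\end{description}
\end{theorem}

Part (i) applies if $|u_0|+|u_0'|=o(x^{-1/2})$ at $+\infty$. This cannot be improved, so that the time average in (b) is needed.

\begin{theorem}[Sharpness of the rate]\label{TH2}\quad\\
For every $\alpha>0$, there is a smooth $u_0$ with $|u_0-Q|+|(u_0-Q)'|\le\alpha(1+|x|)^{-1/2}$ such that for no $c\ge\frac12$ and no function $\rho$ does $\|u(t,\cdot+\rho(t))-Q_c\|_*$ tend to $0$ as $t\to+\infty$.
\end{theorem}

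For large data, the solitons are determined by the Lax operator $L=D-\frac12\Pi u_0$ on the Hardy space (see Section \ref{sec:2}). Let $c_*=\max(0,-2\inf\sigma_{\rm ess}(L))$. The eigenvalues of $L$ below $-c_*/2$ are simple (Lemma \ref{APPROX}). We write them $-c_j/2$, with normalized eigenfunctions $\varphi_j$.

\begin{theorem}[Resolution into solitons ahead of the background]\label{TH3}\quad\\
Let $u_0\in\mathcal X$ be square integrable on $(0,+\infty)$, and let $c>c_*$ be different from the $c_j$. There exist $C,\delta>0$ and positions $\rho_j(t)$ such that, for $t$ large,
$$\Big\|u(t)-\sum_{c_j>c}Q_{c_j}(\cdot-\rho_j(t))\Big\|_{L^2(x>ct)}\le C\Big(\|u_0\|_{L^2(x>\delta t/2)}+t^{-1/2}\Big),$$
$$\rho_j(t)=c_jt+\int_{-t}^tx|\varphi_j|^2\,dx+O(1)=c_jt+O(\log t).$$
\end{theorem}

\begin{remark}
Theorem \ref{TH1}\,(ii) contains the theorem of \cite{KM}, since $H^{1/2}$ solutions are bounded in $H^{1/2}$. On the left, the perturbation may be step-like, almost periodic, or without any structure. Condition (a) holds as soon as $u_0\to0$ at $+\infty$, however slowly. We do not describe the region $x\le c_*t$, and we do not treat data of negative regularity.
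\end{remark}

The proofs of \cite{KM} rely on the conservation of mass and energy, which are now infinite. We use instead the explicit formula, through the unitary operators that play a central role in \cite{GGM} and \cite{BKV}. There are three new difficulties.

(1) The eigenfunctions decay like $1/|x|$, so that they interact with the background at all scales. We control this interaction by an elliptic estimate with holomorphic weights and by an exact identity on the real axis.

(2) Radiation keeps coming from the right. It is estimated by a spectral averaging argument in the time variable, of Kato smoothing type \cite{Ka}.

(3) To prove that (a) is necessary, we need a local conservation law with a positive density and a signed flux. We obtain it from the transformation of Bock and Kruskal \cite{BK} (see also \cite{KLV}), evaluated in the upper half-plane. Testing the Lax operator on reproducing kernels is also an idea used in \cite{Wa}.

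Section \ref{sec:2} collects facts on the Lax operator. Section \ref{sec:3} treats data supported on the left, and Section \ref{sec:4} adds the rest of the data. Theorems \ref{TH1} and \ref{TH2} are proved in Section \ref{sec:5}, and Theorem \ref{TH3} in Section \ref{sec:6}. Section \ref{sec:7} constructs the flow on $\mathcal X$.

\section{The Lax operator with a non-decaying potential}\label{sec:2}

\subsection{Notation and the explicit formula}

We work with $q=u/2$ and $S_c=Q_c/2$, so that $q_t=\partial_x|D|q-\partial_x(q^2)$. We write $\|\cdot\|$ for the $L^2$ norm, $\la f,g\ra=\int f\bar g$ and $\hat f(\xi)=\int e^{-ix\xi}f$. Let $\Pi$ be the projection onto the Hardy space $L^2_+$, and $\Pi_-=1-\Pi$. Elements of $L^2_+$ are holomorphic in $\C_+$, with $|f(z)|\le\|f\|(4\pi\IM z)^{-1/2}$. Let $\mathcal S_+$ be the set of $f\in L^2_+$ with $\hat f\in\mathcal S([0,\infty))$. The Poisson integral of $q$ is denoted by $Pq(z)$.

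Summing Sobolev inequalities over unit intervals gives
\begin{equation}\label{ul}
\|qf\|\le C\|q\|_\ul\|f\|_{H^{3/4}},\qquad \int|q||f|^2\le C\|q\|_\ul\|f\|_{H^{1/4}}^2.
\end{equation}
Thus, for real $q\in L^2_\ul$, the operator $L_qf=Df-\Pi(qf)$ is self-adjoint on $H^1\cap L^2_+$ and bounded below. Its graph norm and its form norm are equivalent to the $H^1$ and $H^{1/2}$ norms.

Set $I_+f=\hat f(0^+)$ and define $G$ by $\widehat{Gf}=i\hat f'$ on $(0,\infty)$. Then
$$Gf=xf+\frac{I_+f}{2\pi i},\qquad (G-z)^{-1}f=\frac{f-f(z)}{x-z}\quad(z\in\C_+).$$
Let $q_0\in C_c^\infty$ be real, let $q(t)$ be the solution, and put $F(t)=\Pi q(t)$. We use the following facts (\cite{G}; see also \cite{GGM} and \cite[Sections 3--4]{BKV}). The operator $G_t=G-2tL_{q_0}$, with domain $\{e^{it\xi^2}\hat f\in H^1(0,\infty)\}$, is maximal dissipative, and $\IM\la G_tf,f\ra=-\frac1{4\pi}|I_+f|^2$. The linear equation
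\begin{equation}\label{peter}
f_t=-if_{xx}-2\partial_x\Pi(qf)+2F_xf
\end{equation}
has a unitary propagator $\Omega_t$ on $L^2_+$, and
\begin{equation}\label{explicit}
\Omega_tL_{q_0}=L_{q(t)}\Omega_t,\qquad \Omega_t\Pi q_0=F(t),\qquad (\Omega_tg)(z)=\frac1{2\pi i}I_+(G_t-z)^{-1}g.
\end{equation}
By the resolvent identity, $\Omega_tG_t=G\Omega_t$. For $z\in\C_+$, we set
$$f_z=(G_t-z)^{-1}\Pi q_0,\qquad v_z=\Omega_tf_z=\frac{F-F(z)}{x-z}=\Pi\frac{q(t)}{x-z}.$$
Since $q(t)=2\RE F$, the function $f_z$ determines the Poisson mean and variance of $q(t)$:
\begin{equation}\label{var}
Pq(t,z)=\RE\frac{I_+f_z}{\pi i},\qquad P(q^2)(t,z)-Pq(t,z)^2=\frac{2\IM z}\pi\|f_z\|^2.
\end{equation}

We record three identities for $L=L_q$, $q\in L^2_\ul$. For $w\in\C_+$ and $f\in H^1\cap L^2_+$,
\begin{equation}\label{comm}
L\frac f{x-\bar w}=\frac{Lf}{x-\bar w}+\frac{if}{(x-\bar w)^2}+\frac1{2\pi i(x-\bar w)}\int\frac{qf}{s-\bar w}\,ds.
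\end{equation}
Taking for $f$ an eigenfunction $\varphi$ and pairing with $\varphi$, we get a local form of Wu's identity \cite{Wu}:
\begin{equation}\label{wu}
\varphi(w)\,\Big\la\Pi\frac q{x-w},\varphi\Big\ra=-i\int\frac{|\varphi|^2}{(x-w)^2}\,dx.
\end{equation}
Finally, let $\omega$ be holomorphic in $\C_+$ with $\omega,\omega'$ bounded, and assume $\chi=|\omega|^2\in\R+H^2$. Put $V=\chi-i\mathcal H\chi$. Then $Vf\in L^2_+$, so the projection in $L$ can be dropped when pairing with $Vf$. Since $\IM(\bar fDf)=-\frac12(|f|^2)'$, we find
\begin{equation}\label{weight}
\RE\la Lf,Vf\ra=\la L\omega f,\omega f\ra+\int\Big(\tfrac12|D|\chi-\IM(\bar\omega\omega')\Big)|f|^2.
\end{equation}

\subsection{A uniform spectral assumption}

Fix $a,\delta,M,r>0$ and an integer $N\ge0$. We say that $q$ satisfies (H) if $\|q\|_\ul\le M$,
\begin{equation}\label{H}
\la L_qf,f\ra\ge-a\|f\|^2-r\|f\|_{L^2(-r,r)}^2\qquad\text{for all $f$},
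\end{equation}
and the spectrum of $L_q$ in $(-\infty,-a)$ consists of $N$ simple eigenvalues $\lambda_j=-c_j/2$, with $c_j\ge2a+6\delta$ and $c_j-c_{j+1}\ge\delta$. We denote by $\varphi_j$ the normalized eigenfunctions and we set $\ell_j(t)=\int_{-t}^tx|\varphi_j|^2$. \emph{Unless otherwise stated, constants depend only on the parameters in {\rm(H)}.}

Given $q_0=q_1+q_2\in L^2+H^1_\ul$, we fix approximations $q^n=q_1^n+q_2^n$ with real $q_i^n\in C_c^\infty$ and
\begin{equation}\label{qn}
\Big\|q_1^n-\frac{n^2q_1}{n^2+x^2}\Big\|+\Big\|q_2^n-\frac{n^2q_2}{n^2+x^2}\Big\|_{H^1}\le\frac1n.
\end{equation}

\begin{lemma}\label{APPROX}
Let $q_0\in\mathcal X$ and $c_*=\max(0,-2\inf\sigma_{\rm ess}(L_{q_0}))$. The eigenvalues of $L_{q_0}$ below $-c_*/2$ are simple. Let $c>c_*$ be such that $-c/2$ is not an eigenvalue. Then there are parameters with $2a+5\delta=c$, and $\eps_1>0$, such that {\rm(H)} holds for every potential within distance $\eps_1$, for $\|\cdot\|_\ul$, of $q_0$ or of some $q^n$ with $n$ large. Moreover $c_j^n\to c_j$ and, up to phases, $\varphi_j^n\to\varphi_j$ in $L^2$.
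\end{lemma}

\begin{proof}
A two-dimensional eigenspace contains, for each $R$, a unit vector with $\varphi(iR)=0$. By \eqref{wu}, $\int R^2(x-iR)^{-2}|\varphi|^2=0$. This is impossible for $R$ large, as the integral tends to $-1$ uniformly on the unit sphere of that space.

Choose $\delta<c/5$ such that $[-\frac c2-\delta,-\frac c2+4\delta]$ is free of spectrum and the $c_j>c$ are $2\delta$-separated. Since $|\la f,\varphi_j\ra|^2\le2\|f\|^2_{L^2(-r,r)}+2\|\varphi_j\|^2_{L^2(|x|>r)}\|f\|^2$, the bound \eqref{H} holds with $a-\delta$ in place of $a$ if $r$ is large. Let $\omega=in/(x+in)$. From $|\omega|^2+|1-\omega|^2=1$ we get $\la Df,f\ra\ge\la D\omega f,\omega f\ra-\frac Cn\|f\|^2$, and so
$$\la L_{|\omega|^2q_0}f,f\ra\ge\la L_{q_0}\omega f,\omega f\ra-\frac Cn\|f\|^2.$$
This transfers \eqref{H}, and the lower bounds on the min-max values, to $|\omega|^2q_0$. The upper bounds and the convergence follow from $(L_{q^n}-\lambda_j)\varphi_j\to0$. By \eqref{ul}, all this is stable under small $L^2_\ul$ perturbations.
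\end{proof}

For $q_0=S_1$, the function $1/(x+i)$ is an eigenfunction with eigenvalue $-\frac12$. Its orthogonal complement is $\Theta L^2_+$, where $\Theta=\frac{x-i}{x+i}$, and $\la L\Theta g,\Theta g\ra=\la Dg,g\ra\ge0$. Hence (H) holds near $S_1$ with
\begin{equation}\label{small}
N=1,\qquad a=\tfrac1{40},\qquad\delta=\tfrac1{100},\qquad|c_1-1|\le C\|q-S_1\|_\ul.
\end{equation}

Fix a smooth $\theta:\R\to[0,1]$, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. The \emph{cut of $q$ at time $t$} is
$$q=q^\flat+q^\sharp,\qquad q^\flat=\theta(x/\delta t)\,q.$$
Objects attached to $q^\flat$ carry the symbol $\flat$.

\begin{lemma}[Eigenfunctions]\label{EIG}
Let $q\in C_c^\infty$ satisfy {\rm(H)}, let $R\ge1$ and $\phi_j=\frac{iR}{x+iR}\varphi_j$. Then $\varphi_j\in\mathcal S_+$, and the following hold.
\begin{description}
\item{\rm(a)} $\|\varphi_j-\phi_j\|_{H^1}+\|(L-\lambda_j)\phi_j\|\le CR^{-1/2}$ and $|\la(L-\lambda_j)\phi_j,\varphi_k\ra|\le C/R$.
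\item{\rm(b)} If $|k(x)|\le\frac R{R+|x|}$ and $|k(x)-k(0)|\le\frac{|x|}R$ on $\{0\}\cup\operatorname{supp}q$, then $|\int kq\varphi_j|\le C$.
\item{\rm(c)} If $q^\flat$ also satisfies {\rm(H)} and $t$ is large, then up to a phase $\|\varphi_j-\varphi_j^\flat\|_{H^1}\le Ct^{-1/2}$, and $t|c_j-c_j^\flat|+|\ell_j(t)-\ell_j^\flat(t)|\le C$.
\end{description}
\end{lemma}

In particular, $\int_{R<|x|<2R}|x||\varphi_j|^2\le C$, so that $\ell_j(t)=O(\log t)$.

\begin{proof}
We drop the index $j$. The relation $\varphi=(D-\lambda)^{-1}\Pi(q\varphi)$ gives $\varphi\in\mathcal S_+$. Identity \eqref{weight} with $\omega=x/(x+iR)$ yields $\la(L-\lambda)\omega\varphi,\omega\varphi\ra\le C/R$. By \eqref{H},
\begin{equation}\label{tail}
\|\omega\varphi\|\le CR^{-1/2},\qquad\text{and thus}\qquad|\varphi(iR)|+|\varphi'(iR)|\le C/R.
\end{equation}
Therefore $\int\frac{iR}{iR-x}q\varphi=2\pi R\,[(D-\lambda)\varphi](iR)$ is bounded. In (b), we have $|k(x)-k(0)\frac{iR}{iR-x}|\le C\frac{R|x|}{R^2+x^2}$, and this remainder contributes at most $C\|\frac{Rq}{x+iR}\|\,\|\omega\varphi\|\le C$. This proves (b). By \eqref{comm} and (b),
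$$(L-\lambda)\phi=-\frac{R\varphi}{(x+iR)^2}+\frac{O(1)}{x+iR},$$
where $O(1)$ is a number. Together with \eqref{tail}, this gives (a).

By (a) and \eqref{ul}, $(L-\lambda^\flat)\varphi^\flat=-\Pi(q^\sharp\varphi^\flat)$ has norm $O(t^{-1/2})$. The spectral gaps give the first part of (c). Pairing with $\varphi$ gives $\lambda-\lambda^\flat=O(1/t)$. The bound on $\ell-\ell^\flat$ follows from $\|x\varphi\|_{L^2(-t,t)}+\|x\varphi^\flat\|_{L^2(-t,t)}\le Ct^{1/2}$.
\end{proof}

\section{Solutions with data supported on the left}\label{sec:3}

In this section, the initial datum $q\in C_c^\infty$ satisfies (H) and is supported in $(-\infty,\delta t]$, with $t$ large. The solution at time $t$ is written $q(t,\cdot)$. Set $b=2a+4\delta$, $\kappa=\delta/b\le\frac14$, $X=\RE z$ and
$$\mathcal Z=\{z\in\C:\ X\ge bt,\ |\IM z|\le\eps_0X\},$$
where $\eps_0\le\frac14$ is to be chosen. On $\mathcal Z$, we have $\delta t\le\kappa X$ and $X-2at\ge4\kappa X$. Any $f\in L^2_+$ is decomposed as $f=\sum\beta_j\varphi_j+f^\perp$, with $\beta_j=\la f,\varphi_j\ra$ and $|\beta|^2=\sum|\beta_j|^2$.

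\begin{proposition}\label{LEFT}
There are $p_j\in\C_+$, with $\rho_j:=\RE p_j=c_jt+\ell_j(t)+O(1)$ and $\IM p_j=c_j^{-1}+O(t^{-1/2})$, such that
\begin{equation}\label{left}
\Big\|q(t,\cdot)-\sum_jS_{c_j}(\cdot-\rho_j)\Big\|_{L^2(x>bt)}+\sum_j\|q(t,\cdot+\rho_j)-S_{c_j}\|_*\le Ct^{-1/2}.
\end{equation}
Moreover, $f_z$ extends holomorphically to $\mathcal Z'=\mathcal Z\setminus\bigcup_j\{|z-\bar p_j|<\frac12\IM p_j\}$, where
\begin{equation}\label{fz}
|\beta|\le C,\qquad\|f_z^\perp\|\le CX^{-1/2},\qquad|f_z(x)|\le CX^{-1/4}x^{-3/4}\quad\text{for }x\ge2\kappa X.
\end{equation}
\end{proposition}

\subsection{The free resolvent}

For compactly supported $g\in L^2$ and $z\in\C$, define
\begin{equation}\label{K}
K_zg=i\int_0^{\infty e^{i\pi/4}}e^{iz\tau+it\tau^2}\,e^{2it\tau D}\,\Pi(e^{-ix\tau}g)\,d\tau.
\end{equation}
This is an entire function of $z$. An integration by parts on the Fourier side shows that $(G-2tD-z)K_zg=\Pi g$, and $K_zg\in\mathcal S_+$ if $g\in C_c^\infty$.

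Let now $z\in\mathcal Z$ and $\operatorname{supp}g\subset(-\infty,\delta t]$. On the ray of integration, $|e^{i(z-x)\tau}|\le e^{-(X+|x|)|\tau|/C}$ for $x\le\delta t$, and $|e^{2it\tau\xi}|\le e^{-t|\tau|\xi}$ for $\xi>0$. Minkowski's inequality gives
\begin{equation}\label{K1}
\|K_zg\|_{H^{3/4}}\le\frac Ct\|g\|,\qquad\|K_zg\|_{L^\infty}\le\frac{C\|g\|}{\sqrt{tX}},\qquad\|K_zg\|_{H^1}\le\frac{C\|g\|_{H^1_\ul}}{\sqrt X}.
\end{equation}
Write $\ell^4L^p$ for the $\ell^4$ norm of the $L^p$ norms on unit intervals. By Mikhlin's theorem, $\la D\ra^{2/3}e^{2it\tau D}\Pi$ has norm at most $C(1+|t\tau|^{-2/3})$ on $L^4$. By Young's inequality, $\la D\ra^{-1/3}$ maps $\ell^4L^2$ to $L^4$ and $L^4$ to $\ell^4L^\infty$. Hence
\begin{equation}\label{K2}
\|K_zg\|_{\ell^4L^\infty}\le\frac Ct\|g\|_{\ell^4L^2}.
\end{equation}
For $s\le\delta t$ and $x>s$, the kernel of $K_z$ satisfies
\begin{equation}\label{K3}
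K_z(x,s)=-\frac1{2\pi}\int_0^{\infty e^{i\pi/4}}\frac{e^{i(z-s)\tau+it\tau^2}}{x-s+2t\tau}\,d\tau,\qquad|\partial_x^kK_z(x,s)|\le\frac{C_k}{(x-s)^{k+1}(X+|s|)}.
\end{equation}
A derivative in $s$ costs a further factor $(x-s)^{-1}+(X+|s|)^{-1}$.

For $g\in C_c^\infty$ and $z\in\C_+$, the function $f=(G_t-z)^{-1}\Pi g$ is the unique solution of
\begin{equation}\label{BS}
f=K_z(g-2tqf).
\end{equation}
Since $qK_z$ is compact on $L^2(\operatorname{supp}q)$, the analytic Fredholm theorem continues $f$ meromorphically to $z\in\C$. Away from the poles, we still have $(G_t-z)f=\Pi g$. Also $f\in\mathcal S_+$, because $K_z$ gains $\frac34$ of a derivative.

\subsection{An elliptic estimate}

Set $\rho_j^0=c_jt+\ell_j(t)$, and let $\phi_j$ be as in Lemma \ref{EIG} with $R=X$.

\begin{lemma}\label{ELL}
Let $\eps_0$ be small and $t$ large. Let $z\in\mathcal Z$, let $g\in C_c^\infty$ be supported in $(-\infty,\delta t]$, and let $f$ solve \eqref{BS}. Put
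$$\gamma=X^{-1/4}\|(X+|x|)^{-3/4}g\|,\qquad\Lambda=\gamma+X^{-1/2}|\beta|,\qquad\Sigma=\sqrt X\gamma+\max_k|\la g,\phi_k\ra|.$$
Then
\begin{equation}\label{ell}
\|f^\perp\|\le C\Lambda,\qquad|f^{(k)}(x)|\le C\Lambda X^{1/4}x^{-3/4-k}\quad(x\ge2\kappa X,\ k\le2).
\end{equation}
If $j$ minimizes $|z-\rho_j^0|$, then
\begin{align}
&\sum_{k\ne j}|\beta_k|\le\frac CX\big(\Sigma+|\beta_j|\log X\big),\label{far}\\
&\big|(\rho_j^0-z)\beta_j-\la g,\phi_j\ra\big|\le C\Big(\sqrt X\gamma+\frac{\log X}X\Sigma\Big)+C\Big(1+\frac{\log t}t|z-\rho_j^0|\Big)|\beta_j|.\label{near}
\end{align}
\end{lemma}

\begin{proof}
\emph{1. The right region.} Let $A=\|f^\perp\|_{L^2(x<2\kappa X)}$ and $x\ge2\kappa X$. In \eqref{BS}, we have $x-s\ge(x+|s|)/C$. We estimate the terms $g$ and $tqf^\perp$ by \eqref{K3} and the Cauchy-Schwarz inequality. Lemma \ref{EIG}\,(b) gives $|\int\partial_x^kK_z(x,s)\,q\varphi_j\,ds|\le Cx^{-k-1}X^{-1}$. Altogether,
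\begin{equation}\label{right}
|f^{(k)}(x)|\le C(\Lambda+A)X^{1/4}x^{-3/4-k},\qquad\text{and so}\qquad\|f^\perp\|\le C(\Lambda+A).
\end{equation}

\emph{2. The left region.} For a large number $n$, let
$$\omega(x)=X^{-1/2}e^{-n\arg(2\kappa+i)}\,(x/X+i)^{-1/2-in},\qquad\chi=|\omega|^2,\qquad V=\chi-i\mathcal H\chi.$$
The function $\arg(y+i)$ is decreasing. Hence, with $C$ independent of $n$, the quantity $(X-2at-x)\chi$ is at least $1/C$ for $x\le2\kappa X$, is nonnegative up to $3\kappa X$, and is at least $-Ce^{-n/C}$ afterwards. By scaling,
$$|V|\le C_nX^{-1/4}(X+|x|)^{-3/4},\qquad|V'|+\big||D|\chi\big|+|\omega\omega'|\le C_nX^{-2}.$$
We pair the equation
$$(G-2tL-z)f^\perp=\Pi g-\sum_j\beta_j(G+c_jt-z)\varphi_j$$
with $Vf^\perp$. The constants in $G$ do not contribute, since $\int Vf^\perp=0$. Taking real parts and using \eqref{weight}, we get
\begin{align*}
&\int(X-x)\chi|f^\perp|^2+2t\la L\omega f^\perp,\omega f^\perp\ra\\
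&\qquad\le C_n(\eps_0+t^{-1})\|f^\perp\|^2+C_n\gamma\|f^\perp\|+\sum_j|\beta_j|\,\big|\la(x+c_jt-z)\varphi_j,Vf^\perp\ra\big|.
\end{align*}
By Lemma \ref{EIG}\,(a) and a dyadic decomposition, $\|xV\varphi_j\|\le C_nX^{-1/2}$. By orthogonality, we may replace $V$ by $V-V(0)$ in $\la\varphi_j,Vf^\perp\ra$, so this term is at most $C_nX^{-3/2}\|f^\perp\|$. In the same way $|\la\omega f^\perp,\varphi_j\ra|\le C_nX^{-1}\|f^\perp\|$, so that
$$\la L\omega f^\perp,\omega f^\perp\ra\ge-a\|\omega f^\perp\|^2-C_nX^{-2}\|f^\perp\|^2.$$
We obtain
$$A^2\le\big(Ce^{-n/C}+C_n(\eps_0+t^{-1})\big)\|f^\perp\|^2+C_n\Lambda\|f^\perp\|.$$
Choose $n$ large, then $\eps_0$ small and $t$ large. In view of \eqref{right}, this proves \eqref{ell}.

\emph{3. The coefficients.} For any $j$, pairing $(G_t-z)f=\Pi g$ with $\phi_j$ gives
$$\la f,x\phi_j\ra+(c_jt-z)\la f,\phi_j\ra-2t\la f,(L-\lambda_j)\phi_j\ra=\la g,\phi_j\ra.$$
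By Lemma \ref{EIG}\,(a), $f^\perp$ contributes $O(\sqrt X\Lambda)$ to the left side, and the $\varphi_k$ contribute $O(|\beta|)$ to its third term. The same lemma gives
$$\la\varphi_j,x\phi_j\ra=\ell_j(t)+O(1+|\log(X/t)|),\qquad\la\varphi_j,\phi_j\ra=1+O(X^{-1}\log X),$$
and, for $k\ne j$, $\la\varphi_k,x\phi_j\ra=O(\log X)$ and $\la\varphi_k,\phi_j\ra=O(X^{-1})$. Thus
$$\big|(\rho_j^0-z)\beta_j-\la g,\phi_j\ra\big|\le C\sqrt X\gamma+C\Big(1+\frac{\log t}t|z-\rho_j^0|\Big)|\beta_j|+C\log X\sum_{k\ne j}|\beta_k|.$$
For all indices but the nearest one, $|z-\rho_k^0|\ge X/C$. Summing over them gives \eqref{far}, and \eqref{near} follows.
\end{proof}

\subsection{Proof of Proposition \ref{LEFT}}

We apply Lemma \ref{ELL} to $f_z$, that is with $g=q$. Then $\Sigma\le C$ by Lemma \ref{EIG}\,(b). If $j$ is the index nearest to $z$, and $Y$ is a large constant,
\begin{equation}\label{beta}
\|f_z-\beta_j\varphi_j\|\le CX^{-1/2}(1+|\beta_j|),\qquad|\beta_j(z)|\le\frac C{|z-\rho_j^0|}\quad\text{if }|z-\rho_j^0|\ge Y.
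\end{equation}

\emph{1. An identity on the real axis.} Since $q(t,\cdot)$ is smooth, $v_z$ is continuous up to $\R$, so $f_z$ has no real pole. Let $z\ge bt$ be real and $m=1-2tf_z$. The equation of $f_z$ reads
$$(x-z)m+2itm'+2tqm=x-z+2tF(z)+2t\Pi_-(qm).$$
Multiply it by $\bar m$ and use $(x-z)f_z=(G-z)f_z-F(z)$. We find that
$$E=(x-z)(|m|^2-1)+2it\bar mm'+2tq|m|^2-2t\,q(t,z)$$
is the conjugate of an element of $L^2_+$. As $\IM E=t(|m|^2)'$, this forces $\RE E=t|D|(|m|^2-1)$. At $x=z$, where $q$ vanishes, we obtain
$$q(t,z)=-\IM(\bar mm')(z)+\frac1{2\pi}\,\mathrm{p.v.}\!\int\frac{|m(s)|^2-|m(z)|^2}{(s-z)^2}\,ds.$$
By \eqref{ell}, $|m^{(k)}|\le C(1+|\beta|)z^{-k}$ for $s\ge2\kappa z$. By \eqref{ell} and Lemma \ref{EIG}\,(a),
$$\Big\|\frac m{s-z}\Big\|_{L^2(s<2\kappa z)}=\frac{2t}z|\beta|+O\big(z^{-1/2}(1+|\beta|)\big).$$
Therefore
\begin{equation}\label{Q}
q(t,z)=\frac{2t^2}{\pi z^2}|\beta|^2+O\Big(\frac{|\beta|(1+|\beta|)}{\sqrt z}+\frac{(1+|\beta|)^2}z\Big).
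\end{equation}
In particular, $q(t,z)=O(1/z)$ if $z$ is at distance at least $\delta t/4$ from all the $\rho_j^0$.

We claim that $|\beta|\le C$ on the real axis. By \eqref{beta}, only the case $|z-\rho_j^0|\le Y$ has to be considered. By \eqref{beta} and \eqref{Q}, $q(t,\cdot)$ is bounded on $\rho_j^0+[2Y,3Y]$. Hence $|q(t,z)|\le C(1+\|v_z\|)\le C(1+|\beta|)$. But \eqref{Q} gives $q(t,z)\ge|\beta|^2/C-C$, and the claim follows.

\emph{2. Localization of the eigenfunction.} Fix $j$ and drop it from the notation. Let $w=\rho^0+iY$ and $\psi=\Omega_t\varphi$. We apply Lemma \ref{ELL} at $z=w$ to $g=\theta(x/\delta t)\theta(-x/\delta t)\varphi$. Here $\|g-\varphi\|\le Ct^{-1/2}$, $\gamma\le C/t$ and $\la g,\phi\ra=1+O(t^{-1/2})$. With $\nu=\la(G_t-w)^{-1}\varphi,\varphi\ra$, and $Y$ large enough, we get
\begin{equation}\label{nu}
\frac1{2Y}\le|\nu|\le\frac2Y,\qquad(G-w)^{-1}\psi=\nu\psi+h,\qquad\|h\|\le Ct^{-1/2}.
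\end{equation}
Define $p$ by $\bar p=w+1/\nu$, so that $|p-\rho^0|\le3Y$. Identity \eqref{wu} for $L_{q(t)}$ gives
$$\beta(w)\psi(w)=-i\la(G-w)^{-2}\psi,\psi\ra=-i\nu^2+O(t^{-1/2}).$$
Both factors on the left are bounded, hence both are bounded away from $0$.

Next, we pair the identity $f_z-f_w=(z-w)(G_t-w)^{-1}f_z$ with $\varphi$. For $z\in\mathcal Z$ with nearest index $j$, this yields
\begin{equation}\label{mob}
\nu(\bar p-z)\beta(z)=\beta(w)+O\big(|z-w|t^{-1/2}(1+|\beta(z)|)\big).
\end{equation}
Taking $z=\RE p$ and using Step 1, we see that $|\IM p|\ge1/C$. Now \eqref{nu} means that
$$\nu(\bar p-x)\psi(x)=\psi(w)+(x-w)h(x).$$
If $\bar p$ were in $\C_+$, evaluation at $\bar p$ would give $\psi(w)=O(t^{-1/2})$. Thus $\IM p\ge1/C$. By \eqref{mob}, $\beta$ is bounded for $|z-\bar p|\ge\frac12\IM p$. This proves the holomorphy in $\mathcal Z'$ and \eqref{fz}.

\emph{3. The profile.} By \eqref{beta} and Step 2,
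$$v_w=\beta(w)\psi+O_{L^2}(t^{-1/2})=\frac{-i\nu}{\bar p-x}+O_{L^2}(t^{-1/2}).$$
Since $F=F(w)+(x-w)v_w$, there is a real constant $d$ such that
\begin{equation}\label{prof1}
\Big\|\frac1{x-w}\Big(q(t,x)-\frac{2\IM p}{|x-p|^2}-d\Big)\Big\|\le Ct^{-1/2}.
\end{equation}
Also $|\beta(w)|=|\nu|(\pi/\IM p)^{1/2}+O(t^{-1/2})$. By \eqref{mob} and \eqref{Q}, for real $z$ with $|z-\rho^0|\le\delta t/4$,
\begin{equation}\label{prof2}
q(t,z)=\frac2{c^2\,\IM p\,|z-p|^2}+O\Big(\frac{t^{-1/2}}{|z-p|}+\frac1t\Big).
\end{equation}
Comparing \eqref{prof1} and \eqref{prof2} on $|x-\RE p|\le1$, we find $d=O(t^{-1/2})$ and $\IM p=c^{-1}+O(t^{-1/2})$. Now \eqref{left} follows from \eqref{prof1}, \eqref{prof2} and the bound $q(t,z)=O(1/z)$ of Step 1. \qed

\section{Comparison with the truncated solution}\label{sec:4}

Let $q\in C_c^\infty$ and its cut $q^\flat$ at a large time $t$ both satisfy (H). Proposition \ref{LEFT} applies to $q^\flat$. Set $m_z=1-2tf_z^\flat$. For $z\in\mathcal Z\cap\C_+$, a direct computation gives
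\begin{equation}\label{diff}
(G_t-z)(f_z-f_z^\flat)=\Pi(q^\sharp m_z).
\end{equation}

\begin{lemma}\label{MM}
There is $e_0>0$ such that the following hold for $z\in\mathcal Z'$.
\begin{description}
\item{\rm(a)} If $\|q\|_{L^2(\delta t/4,\delta t)}\le e_0$, then $|m_z(x)-1|\le C(t/X)^{1/2}$ for $x\ge\delta t/2$.
\item{\rm(b)} If $\|q\mathbf 1_{x>\delta t/4}\|_\ul\le e_0$ and $X\le Ct$, then $\|(m_z-1)\mathbf 1_{[\delta t/2,X]}\|_{\ell^4L^\infty}\le Ct^{1/4}$.
\item{\rm(c)} If $N=1$, $|z-\rho^\flat|\le C$ and $q=q_1+q_2$, then $\|f_z^\flat-\beta\varphi^\flat\|_{H^{3/4}}\le C(1+\|q_1\|+\|q_2\|_{H^1_\ul})\,t^{-1/2}$.
\end{description}
\end{lemma}

\begin{proof}
We omit the symbol $\flat$. Let $\delta t/4\le x_0<x_1\le\delta t/2$ and $d=x_1-x_0$. We have $m-1=-2tK_z(qm)$, and we split $qm$ at $x_0$. For $s<x_0$ and $x\ge x_1$, \eqref{K3} gives $|K_z(x,s)|\le C\frac td(t+|s|)^{-1}(X+|s|)^{-1}$. Write $m=1-2tf_z^\perp-2t\sum\beta_j\varphi_j$. We use \eqref{fz} and the Cauchy-Schwarz inequality for the first two terms, and Lemma \ref{EIG}\,(b) with $R=t$ for the last one. It follows that the part $s<x_0$ contributes at most $C\frac td(t/X)^{1/2}$ to $|m(x)-1|$.

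The part $s>x_0$ is estimated by \eqref{K1}. With $\mu(y)=\sup_{x\ge y}|m-1|$, which is finite, we obtain
$$\mu(x_1)\le Ce_0\,\mu(x_0)+C\frac td(t/X)^{1/2}.$$
Take $Ce_0\le\frac14$ and iterate along the points $(1+2^{-k})\delta t/4$. This proves (a). The same argument with $\mu(y)=t^{-1/4}\|(m-1)\mathbf 1_{[y,X]}\|_{\ell^4L^\infty}$, using \eqref{K2}, proves (b).

For (c), we write
$$f_z^\perp=K_zq-2tK_z(qf_z^\perp)-\beta\big(\varphi+2tK_z(q\varphi)\big).$$
The first term is bounded by \eqref{K1}. By \eqref{K1}, \eqref{ul} and interpolation, the $H^{3/4}$ norm of the second one is at most $\frac12\|f_z^\perp\|_{H^{3/4}}+C\|f_z^\perp\|$. Since $\varphi=(D+\frac c2)^{-1}\Pi(q\varphi)$,
$$\varphi+2tK_z(q\varphi)=2it\int_0^{\infty e^{i\pi/4}}e^{2it\tau D}\,\Pi\Big[\big(e^{i(z-x)\tau+it\tau^2}-e^{ict\tau}\big)q\varphi\Big]d\tau.$$
For $x\le\delta t$, the difference of the exponentials is at most $Ce^{-t|\tau|/C}\big(\frac{|x|}{t+|x|}+\frac{\log t}t\big)$. By Lemma \ref{EIG}\,(a) and \eqref{ul}, the integral is $O(t^{-1/2})$ in $H^{3/4}$.
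\end{proof}

\begin{proposition}\label{L2}
If $\|q\|_{L^2(\delta t/4,\delta t)}\le e_0$, then $\|q(t,\cdot)-q^\flat(t,\cdot)\|_{L^2(x>(2a+5\delta)t)}\le C\|q^\sharp\|$.
\end{proposition}

\begin{proof}
Let $\RE z\ge(2a+5\delta)t$ and $0<\IM z\le1$. By \eqref{explicit} and \eqref{diff}, $F(z)-F^\flat(z)=\Omega_t[\Pi(q^\sharp m_z)](z)$. Lemma \ref{MM}\,(a) allows us to apply Cauchy's formula to $\zeta\mapsto m_\zeta-1$ in $\mathcal Z'$:
$$F(z)-F^\flat(z)=\Omega_t[\Pi q^\sharp](z)+\frac1{2\pi i}\int_{\partial\mathcal Z'}\Omega_t\big[\Pi(q^\sharp(m_\zeta-1))\big](z)\,\frac{d\zeta}{\zeta-z}.$$
We have $|\zeta-z|\ge|\zeta|/C$ on $\partial\mathcal Z$ and $|\zeta-z|\ge1/C$ on the $N$ circles. Take the $L^2$ norm in $\RE z$ and use the unitarity of $\Omega_t$. Since $\int_{\partial\mathcal Z}(t/|\zeta|)^{1/2}|d\zeta|/|\zeta|\le C$, the result is at most $C\|q^\sharp\|$, uniformly as $\IM z\to0$.
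\end{proof}

When $q^\sharp$ is not small in $L^2$, we will use an average in time.

\begin{lemma}[Spectral averaging]\label{KATO}
Let $B=L_q+\text{\rm const}$ be positive and invertible, $z\in\C_+$, $g\in L^2_+$ and $h_s=(G_t-z-2sB)^{-1}g$. Then
$$\int_\R\Big(\IM z\,\|h_s\|^2+\frac1{4\pi}|I_+h_s|^2\Big)ds\le\frac\pi2\la B^{-1}g,g\ra.$$
\end{lemma}

\begin{proof}
Replace first $B$ by the bounded operator $\min(B,k)$. Then $\Phi(s)=\la h_s,g\ra$ is holomorphic near the closed upper half-plane, and
$$\IM\Phi(s)=\IM z\,\|h_s\|^2+\frac1{4\pi}|I_+h_s|^2+2\IM s\,\la Bh_s,h_s\ra.$$
Since $|\Phi|^2\le\la B^{-1}g,g\ra\la Bh_s,h_s\ra$, we get $|\Phi(s)|\le\la B^{-1}g,g\ra/(2\IM s)$. The Herglotz representation gives the bound on $\int_\R\IM\Phi$. As $k\to\infty$, the resolvents converge strongly, because $\mathcal S_+$ is a core. We conclude by Fatou's lemma, applied to $\IM\Phi$.
\end{proof}

\section{Proof of Theorems \ref{TH1} and \ref{TH2}}\label{sec:5}

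Let $q_0=u_0/2=q_1+q_2$. For $\alpha_0$ small, $q_0$, the approximations $q^n$ and their cuts satisfy (H) with \eqref{small}, provided $n$ and the time of the cut are large. Let $-c^+/2$ be the lowest eigenvalue of $L_{q_0}$. We work with $q=q^n$, and we pass to the limit by Proposition \ref{FLOW}. Constants may now depend on $\|q_1\|+\|q_2\|_{H^1_\ul}$.

\subsection{Condition (a) implies asymptotic stability}\label{sec:51}

In this subsection, $o(1)$ denotes a quantity whose upper limit as $n\to\infty$ tends to $0$ as $T\to+\infty$. We cut $q$ at time $T$, and we let $z=\rho^\flat+i/c^+$ or $z=\rho^\flat+2i/c^+$.

\emph{1. An approximate solution.} Set
$$q^\infty=(1-\theta(x/8T))q_2,\qquad v=\Pi\frac{q^\infty}{x-z},\qquad\tilde f=f_z^\flat+v,\qquad B=L+\frac{c_1}2+\frac1T,$$
where $L=L_q$. For $s\ge0$, let $h_s=(G_{T+s}-z-(c_1+\frac2T)s)^{-1}\Pi q-\tilde f$. By \eqref{diff},
$$(G_T-z-2sB)h_s=g+2sB\tilde f,\qquad g=\Pi g_1+2TLv,\qquad g_1=q^\sharp-q^\infty-2Tq^\sharp f_z^\flat.$$

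We have $\|v\|_{H^1}\le CT^{-1/2}$. By Lemmas \ref{MM}\,(c) and \ref{EIG}\,(c), $\tilde f=\beta\varphi+O(T^{-1/2})$ in $H^{1/2}$. Hence $\la B\tilde f,\tilde f\ra\le C/T$.

By Lemma \ref{MM}\,(b), \eqref{fz} and condition (a) of the theorem,
$$\|2Tq^\sharp f_z^\flat\|^2\le C\Big(T\int_0^{2T}q^2\Big)^{1/2}+C\int_{T/2}^\infty q^2\,(T/x)^{3/2}\,dx=o(T).$$
Thus $\|g_1\|^2=o(T)$. Condition (a) also gives $\|q^\infty/x\|^2=o(1/T)$, and so $\|v\|_{H^{1/2}}^2=o(1/T)$. Finally, $g_1$ and $q^\infty$ are supported in $x\ge\delta T/2$, where $\varphi$ has norm $O(T^{-1/2})$. Therefore
$$\la B^{-1}g,g\ra\le C\|g\|_{H^{-1/2}}^2+T|\la g,\varphi\ra|^2=o(T).$$

Let $e(s)^2$ be the sum of $\|h_s\|^2+|I_+h_s|^2$ over the two values of $z$. We apply Lemma \ref{KATO} to $g$ and to $B\tilde f$. For $0<\eps<1$, we obtain
\begin{equation}\label{mean}
\frac1{\eps T}\int_0^{\eps T}e(s)^2\,ds\le\frac{o(1)}\eps+C\eps.
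\end{equation}

\emph{2. Back to the solution.} With $c=c^+$, set
$$\mathcal E(q,y)=\int\frac{(q(x+y)-S_c(x))^2}{x^2+4/c^2}\,dx.$$
The function $S_c/(x^2+4/c^2)$ is a linear combination of two Poisson kernels. By \eqref{var}, $\mathcal E$ is thus a quadratic polynomial in the three numbers $Pq(y+i/c)$, $Pq(y+2i/c)$ and $\|v_{y+2i/c}\|$. For $(q^\flat(T),\rho^\flat)$, these numbers are bounded, and $\mathcal E=o(1)$ by \eqref{left}. Note also that $\RE(I_+v/\pi i)=Pq^\infty(z)=O(1/T)$. By \eqref{var}, we get
\begin{equation}\label{EE}
\mathcal E\big(q(T+s),\,\rho^\flat+(c_1+\tfrac2T)s\big)\le C\big(e(s)+e(s)^2\big)+o(1).
\end{equation}
For each $T$, let $c^+T+y(T)$ be a limit point of $\rho^\flat$ as $n\to\infty$. By Proposition \ref{LEFT} and Lemma \ref{EIG}\,(c), $y(T)=\ell(T)+O(1)$, where $\ell$ refers to $q_0$. From \eqref{mean} and \eqref{EE},
\begin{equation}\label{window}
\limsup_{T\to+\infty}\frac1{\eps T}\int_T^{(1+\eps)T}\big\|u(t,\cdot+c^+t+y(T))-Q_{c^+}\big\|_*^2\,dt\le C\sqrt\eps.
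\end{equation}

\emph{3. The function $\rho$.} Let $T\le T'\le(1+\frac\eps2)T$. We know that $|y(T)-y(T')|\le C$. The windows of $T$ and $T'$ overlap on a length at least $\eps T/2$. For $T$ large, there is thus a time at which both integrands in \eqref{window} are at most $C\sqrt\eps$. Hence $|y(T)-y(T')|\le C\eps^{1/4}$.

Let $\tilde y(t)=\sum_ky(k)\chi(t-k)$, where $\chi\in C_c^\infty$ and $\sum_k\chi(\cdot-k)=1$. Then $\tilde y-y\to0$ and $\tilde y'\to0$. We set $\rho(t)=c^+t+\tilde y(t)$. Covering $[T_0,T]$ by windows, and letting $\eps\to0$ in \eqref{window}, we obtain (b).

\emph{4. Proof of {\rm(i)} and {\rm(ii)}.} Under the assumption of (i), Lemma \ref{MM}\,(a) and \eqref{fz} give $T|f_z^\flat(x)|\le C(T/x)^{3/4}$ for $x\ge\delta T/2$. Therefore
\begin{equation}\label{e0}
e(0)\le C\max_z\|g\|\le C\|q_1\|_{L^2(x>\delta T/2)}+C\sup_{R\ge\delta T/2}\|q_2\|_{H^1(R,2R)}+o(1).
\end{equation}
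By \eqref{EE} with $s=0$, this proves (i). If $u_0\in L^2(0,+\infty)$, we can take $u_2=0$ on $(0,+\infty)$, so (i) applies. The last assertion of (ii) follows from Propositions \ref{LEFT} and \ref{L2}, since $2a+5\delta=\frac1{10}$. \qed

\subsection{Asymptotic stability implies condition (a)}

Assume (b). We may suppose that $\rho(0)=0$, and constants may depend on $\rho$. Here $q=q^n(t)$ and $L=L_{q(t)}$. The spectrum of $L$ lies in $[-a,\infty)$, except for one eigenvalue greater than $-\frac23$, with normalized eigenfunction $\psi$.

For $z=x+iy$ with $y\ge1$, let $k=\sqrt{y/\pi}\,(\cdot-\bar z)^{-1}$, and let $\mu$ be the spectral measure of $L$ for this unit vector. Denote by $\bar\lambda$ and $W$ its mean and variance, and set $\Gamma=\int(1+\lambda)^{-1}d\mu$. Since $\Pi(qk)=(F-F(z)+Pq(z))k$ and $\|Dk\|\le1/y$,
\begin{equation}\label{mom}
\bar\lambda=\frac1{2y}-Pq,\qquad2W+\bar\lambda^2=P(q^2)+O\Big(\frac{1+P(q^2)}y\Big).
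\end{equation}

\emph{1. The Jost function.} Let $J=1+(L+1)^{-1}F$. Then $(D+1-q)J=\overline{J_*}$ with $J_*\in1+L^2_+$. The imaginary part of $JJ_*$ is $\frac12(|J|^2)'$, so that $JJ_*=1+i\Pi(|J|^2)'$. In particular, $|JJ_*(z)-1|\le\|Jk\|^2/y$. Moreover,
$$(L+1)(Jk)=\overline{J_*(z)}\,k+\frac{iJk}{\cdot-\bar z},\qquad\la Jk,k\ra=J(z).$$
For $y\ge Y_0$ large, we deduce successively that $\|Jk\|^2\le C|J_*(z)|^2\Gamma$, that $J(z)=\overline{J_*(z)}\,\Gamma(1+O(1/y))$, and that $|J_*(z)|^2\Gamma=1+O(1/y)$. Hence
\begin{equation}\label{JG}
|J(z)|^2=\Gamma\,(1+O(1/y)).
\end{equation}
Thus $\Lambda=\log J$ is holomorphic for $y>Y_0$. Since $(1+\bar\lambda)^{-1}\le\Gamma\le3$, we have $-C-\log(1+|Pq|)\le\RE\Lambda\le C$. Harnack's inequality for $C-\RE\Lambda$ gives
\begin{equation}\label{bloch}
|\Lambda'(z)|\le\frac Cy\big(1+\log(1+|Pq(z)|)\big)\qquad(y\ge2Y_0).
\end{equation}

\emph{2. A conservation law.} By \eqref{explicit}, $J-1$ and $F$ solve \eqref{peter}. Using $\Pi(qJ)=(D+1)J-1$, we get
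$$J_t=iJ''-2J'+2F'J,\qquad F_t=-iF''-\Pi(q^2)'.$$
Fix $Y\ge2Y_0$ large, and set $\sigma(t,x)=2\RE(\Lambda-F)(t,x+iY)$. With all functions evaluated at $z=x+iY$, we obtain
\begin{equation}\label{cons}
\sigma_t+\partial_x\big(2\sigma-P(q^2)+E\big)=0,\qquad E=2\IM\Big(\Lambda'+F'-\int_z^{z+i\infty}(\Lambda')^2\,d\zeta\Big).
\end{equation}
Note that $|F'|\le P|q|/Y$ and $Pq(z+is)^2\le(1+s/Y)P(q^2)(z)$. With \eqref{bloch}, this gives $|E|\le C(1+P(q^2))/Y$.

\emph{3. Sign of the flux.} By \eqref{mom} and \eqref{JG}, $\sigma=\log\Gamma+\bar\lambda+O(1/Y)$. Jensen's inequality gives
\begin{equation}\label{low}
\sigma+\frac CY\ge\int\big(\lambda-\log(1+\lambda)\big)d\mu\ge\frac1C\la(L+1)^{-1}Lk,Lk\ra.
\end{equation}
For an upper bound, we use $\log s\le s-1$ with $s=(1+\bar\lambda)\Gamma$:
$$\log\Gamma+\bar\lambda\le\bar\lambda-\log(1+\bar\lambda)+\frac1{1+\bar\lambda}\int\frac{(\lambda-\bar\lambda)^2}{1+\lambda}\,d\mu.$$
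In particular, $|\sigma|\le C(P(q^2)+1/Y)$. If $|\la k,\psi\ra|^2\le1/Y$, then $\bar\lambda\ge-2a$, and the same bound gives more precisely
$$2\sigma\le(1-2a)^{-2}P(q^2)+C(1+P(q^2))/Y.$$
In any case, $\sigma\le C+|Pq|$. Since $\frac34(1-2a)^{-2}<1$, we have, for $Y$ large,
\begin{equation}\label{flux}
\tfrac32\sigma-P(q^2)+E\le\frac CY+CY|\la k,\psi\ra|^2.
\end{equation}

\emph{4. Conclusion.} Let $R$ be large and $x_0\in[R,2R]$. The line $x=x_0+t/2$ first meets the curve $x=\rho(t)$ at a time at most $CR$. We integrate \eqref{cons} over the triangle that they form with $\{t=0\}$, and we use \eqref{flux} on the line. Then we average in $x_0$, noting that $\int|\la k,\psi\ra|^2dx\le4\pi Y$. This gives
$$\int_0^R\sigma(0,x)\,dx\le C\int_0^{CR}P(q^2)(t,\rho(t)+iY)\,dt+\frac{CR}Y+CY^2.$$
At $t=0$, \eqref{low} controls $\|Lk\|_{H^{-1/2}}^2$, while $\|q_2k\|_{H^1}\le C$. By interpolation,
$$P(q_2^2)^2\le4\|\Pi(q_2k)\|^4\le C\|\Pi(q_2k)\|_{H^{-1/2}}^2\le C\big(\sigma(0,x)+C/Y+P(q_1^2)\big).$$
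Integrate over $[0,R]$ and let $n\to\infty$. Along the curve, we have $P(q^2)\le C/Y+CY\|\eta(t)\|_*^2$. By (b),
$$\limsup_{R\to+\infty}\frac1R\int_0^RP(q_2^2)(x+iY)\,dx\le CY^{-1/2}.$$
For $R\ge Y$, the integral is at least $\frac14\int_0^Rq_2^2$. Since $Y$ is arbitrary and $q_1\in L^2$, (a) follows. Theorem \ref{TH1} is proved. \qed

\subsection{Proof of Theorem \ref{TH2}}

We focus a sequence of wave packets near the soliton, as in the construction of dispersive blow-up \cite{BS}. Fix $b_0\in C_c^\infty(2,6)$ equal to $1$ on $[3,5]$, and $b_1\in C_c^\infty(3,5)$ with $\int b_1=\frac12$, both real. Let $\eps$ be small, then $d$ large, then $l_0$ large. With $T_l=10^l$, set
$$q_0=S_1+\sum_{l\ge l_0}2\eps T_l^{-1/2}b_0(x/T_l)\cos\Theta_l,\qquad\Theta_l=\frac{(x-x_l)^2}{4T_l}.$$
The cut of $q_0$ at time $T_l$ involves only the previous terms. We can therefore define inductively $x_l=c^\flat T_l+\ell^\flat(T_l)+d$. Then $x_l/T_l\in[\frac12,\frac32]$, and $u_0=2q_0$ satisfies the required bound with $\alpha=C\eps$. The function $\rho$ of Section \ref{sec:51} satisfies $|x_l-d-\rho(T_l)|\le C$ for $l$ large. Here and below, $C$ is independent of $\eps$ and $d$.

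Drop the index $l$, put $s=x/T$ and $k(s)=s(s-x_l/T)b_1''(s)$, and consider
$$h=T^{-1/2}k(s)e^{i\Theta}+\frac{2\eps}T\,sb_1''(s)e^{2i\Theta}-\frac{2\eps}T\,\Pi[sb_1''](s).$$
On the support of $k$, $\Theta'\ge\frac34$. Up to errors $O(T^{-\infty})$ in the Schwartz class, we may thus assume that the first two terms have frequencies in $[\frac14,\infty)$. Then $h\in\mathcal S_+$ and $I_+h=0$, since $\int sb_1''=0$. Moreover, $|\Pi[sb_1''](s)|\le C\min(|s|,s^{-2})$, since also $\int b_1''=0$.

Apply the operator $x-x_l-2TL=x-x_l+2iT\partial_x+2T\Pi q_0$ to $h$. The $l$-th packet times the first term of $h$ produces $2\eps\Pi[k(1+e^{2i\Theta})]$. This is cancelled by the action of $x-x_l+2iT\partial_x$ on the other two terms. All remaining terms are bounded in $L^2$, because $|q_0|\le C(1+|x|)^{-1/2}$. Also $\la q_0,h\ra=\eps\int k+o(1)=\eps+o(1)$ as $l\to\infty$. For $z=x_l+i$ and the approximations $q^n$, we have $\la q^n,h\ra=\la f_z,(x-\bar z-2TL_{q^n})h\ra$. Letting $n\to\infty$ in \eqref{var}, we obtain, for $l$ large,
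\begin{equation}\label{bump}
P(q^2)(T_l,x_l+i)\ge\eps^2/C.
\end{equation}

Suppose that $\|u(t,\cdot+\tilde\rho(t))-Q_c\|_*\to0$ for some $c\ge\frac12$. By \eqref{EE} and \eqref{e0}, we also have $\|\eta(t)\|_*^2\le C\eps$ for $t$ large. So the normalized kernels at $\tilde\rho+i/c$ and at $\rho+i/c^+$ are approximate eigenfunctions of $L_{q^n(t)}$, for $n$ large, with eigenvalues $-c/2$ and $-c^+/2$. This operator has a single eigenvalue below $-a$. Hence the two kernels are almost parallel, which gives $c\le2$ and $|\tilde\rho-\rho|\le C$. Then the upper limit of the left side of \eqref{bump} is at most $C/d^2$. This is a contradiction for $d$ large. \qed

\section{Multi-soliton case}\label{sec:6}

We prove Theorem \ref{TH3}. Apply Lemma \ref{APPROX} to $q_0=u_0/2$. Since $q_0\in L^2(0,+\infty)$, for $t$ large and then $n$ large we have
$$\|q^n\|_{L^2(x>\delta t/4)}\le\min(e_0,\eps_1).$$
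Thus $q^n$ and its cut at time $t$ both satisfy (H), with parameters independent of $t$ and $n$. Propositions \ref{LEFT} and \ref{L2} and Lemma \ref{EIG}\,(c) give
$$\Big\|q^n(t)-\sum_{j=1}^NS_{c_j^n}(\cdot-\rho_j^n)\Big\|_{L^2(x>ct)}\le C\|q^n\|_{L^2(x>\delta t/2)}+Ct^{-1/2},\qquad\rho_j^n=c_j^nt+\ell_j^n(t)+O(1),$$
with $|\ell_j^n(t)|\le C\log t$. For fixed $t$, we let $n\to\infty$ along a subsequence for which the $\rho_j^n$ converge. We conclude by Lemma \ref{APPROX}, Proposition \ref{FLOW} and Fatou's lemma. \qed

\section{Construction of the flow}\label{sec:7}

For smooth bounded data, a global flow is constructed by another method in \cite{Wa}. We need the following version.

\begin{proposition}\label{FLOW}
Let $q_0=q_1+q_2\in L^2+H^1_\ul$ be real. Let $q^n=q_1^n+q_2^n$ with real $q_i^n\in C_c^\infty$. Assume that $q_1^n\to q_1$ in $L^2$, and that $q_2^n$ is bounded in $H^1_\ul$ and tends to $q_2$ in $H^1_{\rm loc}$. Then the solutions $q^n(t)$ are bounded for $\|\cdot\|_*$ on bounded time intervals, and they converge for this norm at each time. The limit depends only on $q_0$. It solves the equation in the sense of distributions, and it is the usual solution if $q_0\in L^2$.
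\end{proposition}

\begin{proof}
\emph{1. Convergence of the resolvents.} Let $t\ne0$ and let $f$ be in the domain of $G_t^0=G-2tD$. The function $f_0=f-\frac{iI_+f}{2\pi(x+i)}$ satisfies $(x+2it\partial_x)f_0=G_t^0f_0$, so that $e^{-ix^2/4t}f_0\in H^1$. Since $|I_+f|^2\le4\pi\|f\|\|G_t^0f\|$, we get, for any $\eps>0$,
$$\sum_k\|f\|_{L^\infty(k,k+1)}^2\le\eps\|G_t^0f\|^2+C_{\eps,t}\|f\|^2.$$
By the Kato-Rellich theorem, $G_t=G-2tL_{q_0}$ is maximal dissipative on the same domain. By dominated convergence, $G_t^nf\to G_tf$ on this domain. The resolvent identity and \eqref{explicit} show that $(G_t^n-z)^{-1}$ converges strongly and that $\Omega_t^n$ converges weakly, to limits determined by $q_0$.

Let $v^n=\Pi(q_2^n/(x-i))$, which converges in $H^1$. Then
$$f^n:=(G_t^n-i)^{-1}\Pi q^n=v^n+(G_t^n-i)^{-1}(\Pi q_1^n+2tL_{q^n}v^n)$$
converges in $L^2$, and $\|f^n\|\le C(1+|t|)$. The limit does not change if we move some $g\in L^2\cap H^1_\ul$ from $q_1$ to $q_2$. Indeed, $v=(G-i)^{-1}\Pi g$ satisfies $(G_t-i)v=\Pi g-2tL_{q_0}v$.

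\emph{2. Bounds.} We have $q^n(t)=d^n(t)+e^n(t)$, where $d^n(t)=Pq^n(t,i)$ and $e^n=2\RE[(x-i)\Omega_t^nf^n]$. Thus $\|e^n(t)\|_*\le C(1+|t|)$. Testing the equation against $\chi\in C_c^\infty$ with $\int\chi=1$, we get
\begin{equation}\label{ode}
\frac d{dt}\Big(d^n+\int\chi e^n\Big)=2d^n\int\chi'e^n+\int\chi'(e^n)^2-\int e^n|D|\chi'.
\end{equation}
By Gronwall's lemma, $d^n$, and hence $\|q^n(t)\|_*$, is bounded on bounded time intervals.

\emph{3. Strong convergence.} Let $g\in\mathcal S_+$ and $g^n=\Omega_t^ng$. The norms $\|Gg^n\|=\|G_t^ng\|$ and $\|L_{q^n(t)}g^n\|=\|L_{q^n}g\|$ are bounded. So $(x+i)g^n$ is bounded in $L^2+L^\infty$, and $q^n(t)g^n$ is bounded in $L^1+L^2$. It follows that $Dg^n$ is bounded in $H^{-3/4}$. Therefore $(g^n)$ is precompact in $L^2$, and $\Omega_t^n$ converges strongly.

Thus $e^n(t)$ converges for $\|\cdot\|_*$, and $d^n(t)$ converges by \eqref{ode}. This convergence suffices to pass to the limit in the equation. For the last assertion, take $q_2^n=0$ and use the continuity of the flow on $L^2$ \cite{IK}.
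\end{proof}

\begin{thebibliography}{99}
\bibitem{BKV} R. Badreddine, R. Killip and M. Vi\c san, Asymptotic stability of Benjamin--Ono multisolitons in $L^2(\R)$, arXiv:2606.12951.
\bibitem{BK} T.L. Bock and M.D. Kruskal, A two-parameter Miura transformation of the Benjamin--Ono equation, Phys. Lett. A \textbf{74} (1979).
\bibitem{BS} J.L. Bona and J.-C. Saut, Dispersive blow-up II. Schr\"odinger-type equations, optical and oceanic rogue waves, Chin. Ann. Math. Ser. B \textbf{31} (2010).
\bibitem{FR} R.L. Frank and L. Read, Direct and inverse scattering for the Benjamin--Ono equation, arXiv:2612.41256.
\bibitem{GGM} L. Gassot, P. G\'erard and P.D. Miller, A proof of the soliton resolution conjecture for the Benjamin--Ono equation, arXiv:2601.10488.
\bibitem{G} P. G\'erard, An explicit formula for the Benjamin--Ono equation, Tunis. J. Math. \textbf{5} (2023).
\bibitem{IK} A.D. Ionescu and C.E. Kenig, Global well-posedness of the Benjamin--Ono equation in low-regularity spaces, J. Amer. Math. Soc. \textbf{20} (2007).
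\bibitem{ILS} R. Iorio, F. Linares and M. Scialom, KdV and BO equations with bore-like data, Differential Integral Equations \textbf{11} (1998).
\bibitem{Ka} T. Kato, Wave operators and similarity for some non-selfadjoint operators, Math. Ann. \textbf{162} (1966).
\bibitem{KM} C.E. Kenig and Y. Martel, Asymptotic stability of solitons for the Benjamin--Ono equation, Rev. Mat. Iberoam. \textbf{25} (2009); arXiv:0803.3683.
\bibitem{KLV} R. Killip, T. Laurens and M. Vi\c san, Sharp well-posedness for the Benjamin--Ono equation, Invent. Math. \textbf{236} (2024).
\bibitem{PT} H.-Y. Pan and S.-F. Tian, Soliton resolution conjecture for the Benjamin--Ono equation in the sharp well-posedness space, arXiv:2605.25327.
\bibitem{Wa} Y. Wang, Global well-posedness of the Benjamin--Ono equation with non-decaying initial data, arXiv:2612.39474.
\bibitem{Wu} Y. Wu, Simplicity and finiteness of discrete spectrum of the Benjamin--Ono scattering operator, SIAM J. Math. Anal. \textbf{48} (2016).
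\end{thebibliography}

\end{document}
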